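# The exponential rate in Turán's problem for the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma_d$ and $\rho_d$ be the least asymptotic densities of a set of vertices, respectively edges, of the hypercube $Q_n$ that meets every $d$-dimensional subcube. We prove that $\gamma_d=O(d^2\,2^{-d})$ and $\rho_d=O((\log d)^3\,2^{-d})$. These bounds match the lower bounds of Alon, Krech and Szabó up to polynomial factors. In particular $\gamma_d^{1/d}\to1/2$, which answers a question of Ellis, Ivan and Leader. We also determine the least density of a set meeting all $(r,s,t)$-daisies up to a factor $O(t^2)$, uniformly for $2\le s\le t-2$.

## 1. Introduction

Identify the vertices of $Q_n$ with the subsets of $[n]$. An *$\ell$-face*, or *$\ell$-cube*, is an $\ell$-dimensional subcube. For $0\le\ell\le d\le n$, let $h_\ell(n,d)$ be the least proportion of the $\ell$-faces of $Q_n$ that one can choose so that every $d$-cube contains a chosen face. Averaging shows that $h_\ell(n,d)$ is nondecreasing in $n$ and that
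$$h_\ell(n,d)\ge \frac1{N(d,\ell)},\qquad\text{where } N(d,\ell)=\binom d\ell2^{d-\ell}. \tag{1}$$
Put $\gamma_d=\lim_n h_0(n,d)$ and $\rho_d=\lim_n h_1(n,d)$. Then $1-\gamma_d$ and $1-\rho_d$ are the vertex and edge Turán densities of $Q_d$ in the hypercube.

### Previous results

Kostochka [6] and Johnson and Entringer [5] proved $\gamma_2=1/3$. Alon, Krech and Szabó [2] studied general $d$ and proved
$$\Omega\Big(\frac{\log d}{2^{d}}\Big)\le\gamma_d\le\frac1{d+1},\qquad \Omega\Big(\frac{\log d}{d\,2^{d}}\Big)\le\rho_d\le O\Big(\frac1{d^2}\Big).$$
It was a folklore conjecture that $\gamma_d=1/(d+1)$; see [3]. Ellis, Ivan and Leader [4] disproved it by showing that $\gamma_d,\rho_d=O(2^{-d/8})$, and they asked for the true exponential rate of $\gamma_d$.

Alon [1] sharpened the analysis of their construction to $\gamma_d\le2^{-d/2+o(d)}$. Since $\rho_d\le2\gamma_d$, the same bound holds for edges. These are the best earlier upper bounds for large $d$ that we know of. They leave an exponential gap.

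### New results

We close that gap, for faces of every dimension.

**Theorem 1.** For all $n\ge d\ge1$ and $0\le\ell\le d$,
$$h_\ell(n,d)\le \frac{112\,d^2}{N(d,\ell)}.$$
In particular $\gamma_d\le112\,d^2\,2^{-d}$ and, by (1),
$$\lim_{d\to\infty}\gamma_d^{1/d}=\lim_{d\to\infty}\rho_d^{1/d}=\frac12 .$$

For edges, a second construction saves almost another factor of $d$.

**Theorem 2.** There is an absolute constant $C$ such that $h_1(n,d)\le C(\log d)^3\,2^{-d}$ for all $n\ge d\ge2$. Equivalently,
$$\operatorname{ex}(Q_n,Q_d)\ge\Big(1-\frac{C(\log d)^3}{2^d}\Big)\,n2^{n-1}.$$

The method also works within a single layer. An *$(r,s,t)$-daisy* $\mathcal D_r(s,t)$, introduced in [3], consists of the unions of a fixed $(r-s)$-set, the *stem*, with all $s$-subsets of a disjoint set of $t$ *petals*. Write $\pi$ for hypergraph Turán density.

Ellis, Ivan and Leader [4] determined $1-\lim_r\pi(\mathcal D_r(2,t))$ asymptotically as $t\to\infty$. They also gave bounds for larger $s$, such as $O(2^{-s})$ when $s$ is even and $t=8s+1$. Pejić [7] recently found the order of magnitude $\Theta_s(t^{1-s})$ for each fixed $s$. The next theorem is new when $s$ and $t-s$ both grow.

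**Theorem 3.** There is an absolute constant $C$ with the following property. For all $2\le s\le t-2$ and $n\ge r\ge s$, some family of density at most $Ct\log\binom ts/\binom ts$ in $\binom{[n]}r$ meets every $(r,s,t)$-daisy. Hence, for every $r\ge s$,
$$\binom ts^{-1}\le 1-\pi(\mathcal D_r(s,t))\le Ct^2\binom ts^{-1}.$$

The lower bound here is the trivial averaging bound.

### Method and credit

Labelling coordinates by vectors over a finite field goes back to [4]. Our starting point is the work of Patkós and Tompkins [8] on forbidden subposets. They select a set $A$ according to whether the span $W(A)$ of its random labels contains a fixed vector $u$. In a separate argument they use two further facts. Distinct sets whose union has independent labels have distinct spans, and a subspace of bounded codimension has boundedly many superspaces.

We combine these ideas. We replace $u$ by a fixed subspace $U$ of bounded dimension, and give $A$ the *colour* $W(A)\cap U$. Every $d$-cube that avoids a very sparse set of bad vertices then receives $2^d$ different colours. The number of possible colour patterns does not depend on $n$, so a sparse random set of colours meets all of them.

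A closely related map, with one-dimensional values, was used by Pikhurko, Yang and Zhu [9] for another Turán problem. Choosing colour classes at random is standard; see for example the treatment of hypergraph products in [7].

### Notation

Logarithms are natural unless a base is shown. A $d$-cube $Q$ has a *bottom* $S$ and a *top* $S\cup\{x_1,\dots,x_d\}$, where $x_1<\dots<x_d$. For $Y\subseteq[d]$ put
$$Q(Y)=S\cup\{x_i:i\in Y\}.$$
This identifies $Q$ with $Q_d$. If $P$ is a set of faces of $Q_d$, then $Q(P)$ is the corresponding set of faces of $Q$. A face is determined by its bottom and top.

## 2. The colouring

Fix integers $0\le a\le b$ and $m\ge1$. Let $V=\mathbb F_2^{\,b+m}$, and fix a subspace $U$ of codimension $\max(a-m,0)$. Then
$$\dim U\le b-a+2m. \tag{2}$$
Choose labels $\phi(x)\in V$, for $x\in[n]$, independently and uniformly. Put
$$W(A)=\operatorname{span}\{\phi(x):x\in A\},\qquad c(A)=W(A)\cap U.$$
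Call $A$ *good* if the labels $(\phi(x))_{x\in A}$ are linearly independent and $W(A)+U=V$. Otherwise call $A$ *bad*.

**Lemma 4.** If $a\le|A|\le b$, then $\Pr(A\text{ is bad})\le2^{1-m}$.

*Proof.* Each nonempty subset of $A$ has label sum zero with probability $2^{-b-m}$. So the labels are dependent with probability at most $2^{-m}$.

If $W(A)+U\ne V$, then some nonzero linear functional vanishing on $U$ also vanishes on all labels of $A$. There are fewer than $2^{a-m}$ nonzero functionals vanishing on $U$. Each vanishes on all the labels with probability $2^{-|A|}\le2^{-a}$. So this event also has probability at most $2^{-m}$. ∎

The *pattern* of a $d$-cube $Q$ is the map $Y\mapsto c(Q(Y))$ on $2^{[d]}$.

**Lemma 5.** There is a list of at most $2^{(\dim U)^2}$ injective maps, depending only on $U$ and $d$, that contains the pattern of every $d$-cube whose bottom and top are good.

*Proof.* Let $Q$ be such a cube, with bottom $S$, and put $K=c(S)$. Since $W(S)+U=V$, we can choose $u_i\in U$ with $\phi(x_i)-u_i\in W(S)$. Then
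$$W(Q(Y))=W(S)+\operatorname{span}\{u_i:i\in Y\}.$$
The second summand lies in $U$, so intersecting with $U$ gives
$$c(Q(Y))=K+\operatorname{span}\{u_i:i\in Y\}. \tag{3}$$
The top has independent labels. Hence $u_1,\dots,u_d$ are independent modulo $W(S)$, and therefore modulo $K$. So the map (3) is injective.

Every injective map of the form (3) is specified by a sequence of $\dim U$ vectors of $U$: first $u_1,\dots,u_d$, then a basis of $K$, then zeros. This gives the count. ∎

We choose colours with the following standard lemma.

**Lemma 6.** Let $H\ge0$ and $M>0$. Let $\mathcal G$ be a family of at most $e^H$ subsets of a finite set $\Omega$, each of size at least $M$. There is a random set $T\subseteq\Omega$ that always meets every member of $\mathcal G$ and satisfies $\Pr(\omega\in T)\le2(H+1)/M$ for every $\omega\in\Omega$.

*Proof.* Let $p=(H+1)/M$. If $p\ge1$, take $T=\Omega$. Otherwise include each element independently with probability $p$. Some member of $\mathcal G$ is missed with probability at most $e^He^{-pM}<1/2$. Condition on no member being missed. ∎

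## 3. Proof of Theorem 1

For $a\in\{0,d,2d,\dots\}$, the *window* starting at $a$ is
$$\{A\subseteq[n]:a\le|A|<a+2d\}.$$
Every $d$-cube lies in some window, and every vertex lies in at most two windows. We state the main step in a form that also serves for Theorem 2.

**Proposition 7.** Fix a window, $H\ge0$ and $M>0$. Let $\mathcal P$ be a collection of at most $e^H$ sets of faces of $Q_d$, each containing at least $M$ faces. There are a random set $B$ of vertices and a random set $Z$ of faces, both within the window, such that:

1. for every vertex $A$ and every face $f$,
$$\Pr(A\in B)\le2\cdot4^{-d},\qquad \Pr(f\in Z)\le\frac{52d^2+2H}{M};$$
2. in every outcome, if $Q$ is a $d$-cube in the window whose bottom and top are not in $B$, then $Z\cap Q(P)\neq\varnothing$ for all $P\in\mathcal P$.

*Proof.* Let the window start at $a$. Use Section 2 with $b=a+2d$ and $m=2d$, and let $B$ be the set of bad vertices in the window. Lemma 4 gives the bound for $B$. By (2) we have $\dim U\le6d$, so the list in Lemma 5 has at most $2^{36d^2}\le e^{25d^2}$ patterns.

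Colour each face by the ordered pair of colours of its bottom and top. Let $\Omega$ be the set of ordered pairs of subspaces of $U$. Each pattern on the list is injective, so it maps each $P\in\mathcal P$ to a subset of $\Omega$ of size at least $M$. These subsets form a family of size at most $e^{25d^2+H}$ that does not depend on $\phi$.

Choose $T$ for this family by Lemma 6, independently of $\phi$. Let $Z$ be the set of faces in the window whose colour lies in $T$. Then (2) of the proposition holds by Lemma 5. Conditioning on $\phi$ gives $\Pr(f\in Z)\le2(25d^2+H+1)/M$, which proves the remaining bound. ∎

*Proof of Theorem 1.* In each window apply Proposition 7, where $\mathcal P$ has one member, the set of all $\ell$-faces of $Q_d$. Thus $H=0$ and $M=N(d,\ell)\le3^d$. Select every $\ell$-face of the window that lies in $Z$ or has its bottom or top in $B$.

Let $Q$ be a $d$-cube in the window. If its bottom or top is in $B$, then any $\ell$-face of $Q$ containing that vertex is selected. Otherwise $Q$ contains an $\ell$-face in $Z$.

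A given $\ell$-face lies in at most two windows. So it is selected with probability at most
$$2\Big(\frac{52d^2}{N(d,\ell)}+4\cdot4^{-d}\Big)\le\frac{112\,d^2}{N(d,\ell)}.$$
Some outcome selects at most this proportion of the $\ell$-faces. ∎

The probability bounds in Proposition 7 hold for each vertex separately. This lets us treat larger alphabets.

**Corollary 8.** For $v\ge2$ and $n\ge d\ge1$, some set of at most $108(v-1)^2d^2\,v^{n-d}$ points of $\{0,\dots,v-1\}^n$ meets every subgrid obtained by fixing $n-d$ coordinates.

Such a set is a covering array of strength $n-d$. It must have at least $v^{n-d}$ points.

*Proof.* Encode a point $z$ by the set
$$\{(i,j):1\le j\le z_i\}\subseteq[n]\times[v-1],$$
and order this ground set lexicographically. Put $D=(v-1)d$. Each subgrid is encoded by $Q(P)$ for some $D$-cube $Q$, where $P$ is one fixed set of $v^d$ vertices of $Q_D$ that includes its bottom and top.

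Apply Proposition 7 in each window, with $D$ in place of $d$ and $\mathcal P=\{P\}$. Select the points whose encodings lie in $B\cup Z$. Every subgrid is met. Since $v^d\le2^D$, each point is selected with probability at most
$$2(52D^2v^{-d}+2\cdot4^{-D})\le108D^2v^{-d}.\qquad∎$$

## 4. Proof of Theorem 2

The factor $d^2$ in Theorem 1 is the logarithm of the number of patterns. We now build a second colouring that needs only $\exp(O(d\log^3d))$ patterns. It can be far from injective on a cube. In that case the cube contains many edges of a rare kind, and Proposition 7 hits it cheaply.

By adjusting $C$ we may assume that $d$ is large. Fix the window starting at $a$. It suffices to construct a random set of edges that meets every $d$-cube in the window and contains each edge with probability $O((\log d)^32^{-d})$. All vertices and edges below lie in this window.

Put
$$\lambda=128\,d\log d,\qquad k=\lceil6(\lambda+1)\rceil,\qquad w=\lfloor2\log_2d\rfloor,\qquad M=\frac{2^d}{d^4}.$$
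For large $d$ we have $k\le d^2$, $k2^{-w}\le1/16$ and $d-2w\ge2$.

### 4.1 Tokens

Take $R=\lceil\lambda(1-1/d)^{-a}\rceil$ *tokens*. Each $x\in[n]$ *kills* each token with probability $1/d$. Each token also gets a uniformly random *name* in $[d^{12}]$. All these choices are independent.

A token is *alive* at $A$ if no element of $A$ kills it. Since $(1-1/d)^{2d}\ge1/16$, the expected number $\mu_A=R(1-1/d)^{|A|}$ of tokens alive at $A$ satisfies
$$8d\log d\le\mu_A\le\lambda+1.$$
Let $\kappa(A)$ be the set of names of the tokens alive at $A$. We need three rare events.

- A vertex $A$ is *crowded* if more than $k$ tokens are alive at it. This has probability at most $\mu_A^k/k!\le(e/6)^k\le4^{-d}$.
- A vertex $A$ is *ambiguous* if two tokens alive at it share a name. This has probability at most $\mu_A^2d^{-12}\le d^{-8}$.
- An edge $(A,A\cup\{x\})$ is *null* if $x$ kills no token alive at $A$. This has probability $(1-\mu_A/(Rd))^R\le e^{-\mu_A/d}\le d^{-8}$.

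Call an edge *defective* if it is null or its bottom is ambiguous. Each edge is defective with probability at most $2d^{-8}$.

### 4.2 Cubes with many defective edges

A *record* is a list of at most $k$ pairs $(D,\nu)$, with $D\subseteq[d]$ and $\nu\in[d^{12}]$. Regard an entry $(D,\nu)$ as a token named $\nu$ that is alive at $Y\subseteq[d]$ exactly when $D\cap Y=\varnothing$. In this way each record determines a set of defective edges of $Q_d$. For large $d$, the number of records is at most
$$(2^dd^{12}+1)^k\le e^{d^3}.$$

Let $Q$ be a $d$-cube whose bottom is not crowded. For each token $\tau$ alive at its bottom, put
$$D_\tau=\{i\in[d]:x_i\text{ kills }\tau\}.$$
These sets and the names of their tokens form the *record of $Q$*. Its defective edges correspond exactly to the defective edges of $Q$.

Let $\mathcal P$ be the collection of those defective-edge sets of records that have size at least $M$. This collection does not depend on the random tokens. Apply Proposition 7 to $\mathcal P$ with $H=d^3$, and choose $(B,Z)$ independently of the tokens. Define:

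- $E_1$, the set of edges with an endpoint that is crowded or lies in $B$;
- $E_2$, the set of defective edges that lie in $Z$.

For every edge $f$,
$$\Pr(f\in E_1)\le6\cdot4^{-d},\qquad \Pr(f\in E_2)\le2d^{-8}\cdot\frac{52d^2+2d^3}{M}=O\Big(\frac1{d\,2^d}\Big). \tag{4}$$

Call a $d$-cube *regular* if its bottom is not crowded and it has fewer than $M$ defective edges. Every other $d$-cube contains an edge of $E_1\cup E_2$. Indeed, if it has no edge of $E_1$, then its bottom is not crowded and its bottom and top avoid $B$. Its defective edges then form a member of $\mathcal P$, so one of them lies in $Z$.

### 4.3 Regular cubes

A *sketch* is a record in which every set $D$ has size at most $w$. The number of sketches is at most
$$\big((d+1)^wd^{12}+1\big)^k=\exp\big(O(d\log^3d)\big). \tag{5}$$

Given a sketch $\sigma$, call $Y\subseteq[d]$ *clean* if it meets every listed set of size exactly $w$. At most $k2^{d-w}\le2^d/16$ sets $Y$ are not clean. Let $\kappa_\sigma(Y)$ be the set of names of the entries alive at $Y$, and put
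$$\Gamma(\sigma)=\big\{(\kappa_\sigma(Y),\,\kappa_\sigma(Y\cup\{i\})):Y\text{ is clean},\ i\notin Y\big\}.$$
Note that every superset of a clean set is clean.

Let $Q$ be regular. Call a token $\tau$ in its record *light* if $|D_\tau|<w$, and *heavy* otherwise. Form a sketch $\sigma_Q$ by replacing $D_\tau$, for each heavy token, by its first $w$ elements. If $Y$ is clean, then no heavy token is alive at $Y$, either in the record or in the sketch. Therefore
$$\kappa(Q(Y))=\kappa_{\sigma_Q}(Y)\qquad\text{for every clean }Y. \tag{6}$$

**Claim.** If $Q$ is regular, then $|\Gamma(\sigma_Q)|\ge d\,2^{d-2}$.

*Proof.* First, the light tokens have distinct names. Otherwise two light tokens with the same name would both be alive throughout a subcube of $Q$ of dimension $d-2w\ge2$. That subcube has at least $2^{d-2w}\ge M$ edges, and all of them would be defective. This contradicts regularity.

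Call $Y$ *sound* if it is clean and $Q(Y)$ is not an endpoint of a null edge of $Q$. At most $2^d/16+2M\le2^d/8$ sets $Y$ are not sound.

Suppose that distinct sound sets $Y,Y'$ satisfy $\kappa(Q(Y))=\kappa(Q(Y'))$. Only light tokens are alive at these two vertices, and their names are distinct. So the same tokens are alive at both vertices. By symmetry we may choose $i\in Y'\setminus Y$. Then $x_i$ kills no token alive at $Q(Y)$, so the edge from $Q(Y)$ to $Q(Y\cup\{i\})$ is null. This contradicts the soundness of $Y$.

By (6), distinct edges with two sound endpoints therefore give distinct elements of $\Gamma(\sigma_Q)$. The number of such edges is at least $d2^{d-1}-d2^d/8\ge d2^{d-2}$. ∎

Apply Lemma 6 to the family of all sets $\Gamma(\sigma)$ of size at least $d2^{d-2}$, and choose $T$ independently of the tokens. Let $E_3$ be the set of edges $(A,A\cup\{x\})$ with
$$(\kappa(A),\,\kappa(A\cup\{x\}))\in T.$$
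By the Claim and (6), every regular cube contains an edge of $E_3$. By (5), every edge $f$ satisfies
$$\Pr(f\in E_3)=O\Big(\frac{d\log^3d}{d\,2^{d-2}}\Big)=O\Big(\frac{\log^3d}{2^d}\Big).$$
Together with (4), this shows that $E_1\cup E_2\cup E_3$ has the required properties. Taking the union over all windows and averaging proves Theorem 2. ∎

## 5. Proof of Theorem 3

A daisy contains neither the bottom nor the top of the cube that it spans, so Lemma 5 does not apply. We show instead that if all members of a daisy are good, then at least half of them have distinct colours.

We may assume $n\ge r-s+t$, since otherwise there are no daisies. Complementation in $[n]$ exchanges $(r,s,t)$-daisies with $(n-r,t-s,t)$-daisies. So we may also assume $s\le t/2$. Let $s_0$ be a sufficiently large absolute constant.

### 5.1 The case $s<s_0$

This case follows from Pejić's construction [7], which we recall. The finitely many pairs $(s,t)$ with $t<3s$ are absorbed into $C$. For $t\ge3s$, choose a power of two $q$ with $t/(3s)\le q\le t/s-1$ and $q\ge2$.

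Label $[n]$ independently and uniformly from $\mathbb F_q^{\,r-s+2}$, and select the $r$-sets whose labels do not span. By a union bound over hyperplanes, each set is selected with probability at most
$$2q^{1-s}=O_s\Big(t\Big/\binom ts\Big).$$
The labels of a stem lie in a subspace of codimension two. The $q+1$ hyperplanes containing this subspace cover the whole space. Since $t\ge s(q+1)$, one of them contains the labels of $s$ petals. So every daisy has a selected member.

### 5.2 The case $s\ge s_0$

Use Section 2 with $a=b=r$ and $m=\lceil\log_2\binom ts\rceil\le t$. Then $\dim U\le2m$.

Consider a daisy with stem $S$ and petals $x_1,\dots,x_t$. Write its members as $A_X=S\cup\{x_i:i\in X\}$ for $X\in\binom{[t]}s$, and suppose that all of them are good.

**Describing the colours.** Let $E=\mathbb F_2^t$, with standard basis $e_1,\dots,e_t$. Let $E_X$ be the subspace of vectors supported on $X$. Define a linear map $\psi:E\to V$ by $\psi(e_i)=\phi(x_i)$, and put
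$$K=W(S)\cap U,\qquad K_1=\psi^{-1}(W(S)),\qquad K_2=\psi^{-1}(W(S)+U).$$
Choose a linear map $\theta:K_2\to U$ with $\psi(z)-\theta(z)\in W(S)$ for all $z\in K_2$. This can be done on a basis of $K_2$. Then
$$c(A_X)=K+\theta(K_2\cap E_X),\qquad \theta^{-1}(K)=K_1. \tag{7}$$
To check the first identity, let $u\in c(A_X)$. Then $u\in W(S)+\psi(z)$ for some $z\in E_X$. Since $u\in U$, we get $z\in K_2$ and $u-\theta(z)\in K$. The reverse inclusion and the second identity follow directly from the choice of $\theta$.

Every $A_X$ has independent labels, so $K_1\cap E_X=0$ for all $X$. Hence every nonzero vector of $K_1$ has weight at least $s+1$.

Also $W(A_X)+U=V$, so $K_2+E_X=E$ for all $X$. Hence no nonzero vector of $K_2^\perp$ vanishes on $s$ coordinates. Every such vector therefore has weight at least $t-s+1$.

Let $\beta=\dim K_2^\perp$. Each coordinate is nonzero on at most half of $K_2^\perp$, so
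$$(2^\beta-1)(t-s+1)\le t\,2^{\beta-1}.$$
This is the Plotkin bound. Since $t\ge2s$, it gives
$$2^\beta\le\frac{2(t-s+1)}{t-2s+2}\le s+1. \tag{8}$$

**Counting patterns.** By (7), the map $X\mapsto c(A_X)$ is determined by $(K_2,K,\theta)$. By (8) we have $\beta\le m$, so there are at most $2^{tm}$ choices for $K_2$. There are at most $2^{4m^2}$ choices for $K$, and then at most $2^{2mt}$ choices for $\theta$. Thus the map belongs to a list of at most $2^{7tm}$ maps that does not depend on $\phi$.

**Distinct colours.** Put $j=\beta+1$. By (8), $j=O(\log s)$. Call $X$ *nice* if

- (a) every nonzero vector of $K_2^\perp$ has at least two ones in $X$, and
- (b) every nonzero vector of $K_1$ has more than $j$ ones outside $X$.

We claim that distinct nice sets have distinct colours. Suppose that $X\ne X'$ are nice and $c(A_X)=c(A_{X'})$. Choose $i\in X\setminus X'$.

By (a), the vectors $e_h$ with $h\in X\setminus\{i\}$ span the $\beta$-dimensional space $E/K_2$. So $e_i$ is congruent modulo $K_2$ to a sum of at most $\beta$ of them. This gives $z\in K_2\cap E_X$ of weight at most $j$ with $z_i=1$.

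By (7), there is $z'\in K_2\cap E_{X'}$ with $\theta(z+z')\in K$, that is, with $z+z'\in K_1$. The vector $z+z'$ is nonzero at $i$ and has at most $j$ ones outside $X'$. This contradicts (b) for $X'$.

**At least half of the sets are nice.** Put $\alpha=t/s\ge2$. Then $t\le\alpha^{1+\log_2s}$ and $\binom ts\ge\alpha^s$.

A nonzero vector of $K_2^\perp$ has at most $s-1$ zeros, so it violates (a) for at most $t$ sets $X$. By (8) there are at most $s$ such vectors. For $s\ge s_0$, the proportion of sets violating (a) is therefore at most
$$\frac{st}{\binom ts}\le\alpha^{2+2\log_2s-s}\le\frac14.$$

A vector of $K_1$ that violates (b) for some $X$ has weight between $s+1$ and $s+j$. Two different such vectors differ in at least $s+1$ places. So their supports share fewer than $g=\lceil s/2\rceil+j$ elements. Here $g<s$, because $s\ge s_0$. Counting $g$-subsets of the supports shows that there are at most $\binom tg/\binom sg$ such vectors.

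If such a vector violates (b) for $X$, then its support differs from $X$ in at most $2j-1$ places. So it does so for at most $t^{2j}$ sets $X$. The proportion of sets violating (b) is therefore at most
$$\frac{t^{2j}\binom tg}{\binom sg\binom ts}=\frac{t^{2j}}{\binom{t-g}{s-g}}\le\alpha^{2j(1+\log_2s)-(s-g)}\le\frac14 .$$
The last step holds for $s\ge s_0$, since the exponent is $-s/2+O(\log^2s)$.

**Conclusion.** Every daisy whose members are all good has at least $\frac12\binom ts$ colours. Its set of colours belongs to a fixed family of at most $2^{7tm}$ sets.

Apply Lemma 6 to the members of this family that have size at least $\frac12\binom ts$, and choose $T$ independently of $\phi$. Select every $r$-set that is bad or has its colour in $T$. Then every daisy has a selected member. Each $r$-set is selected with probability at most
$$2^{1-m}+\frac{4(7tm+1)}{\binom ts}=O\bigg(\frac{t\log\binom ts}{\binom ts}\bigg).$$
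Averaging proves Theorem 3. ∎

## 6. What remains open

The exponential rates are now determined, but the polynomial factors are not. Together with [2], our results give
$$\Omega(\log d)\le2^d\gamma_d\le O(d^2),\qquad \Omega\Big(\frac{\log d}d\Big)\le2^d\rho_d\le O(\log^3d).$$
The argument of Section 4 does not transfer directly to vertices. Null edges are rare, but for large $n$ almost every vertex is an endpoint of one. Our bounds also give nothing new for small $d$, such as Erdős's problem of determining $\rho_2$.

## References

1. N. Alon, Erasure list-decodable codes and Turán hypercube problems, *Finite Fields Appl.* 100 (2024), 102513.
2. N. Alon, A. Krech and T. Szabó, Turán's theorem in the hypercube, *SIAM J. Discrete Math.* 21 (2007), 66–72.
3. B. Bollobás, I. Leader and C. Malvenuto, Daisies and other Turán problems, *Combin. Probab. Comput.* 20 (2011), 743–747.
4. D. Ellis, M.-R. Ivan and I. Leader, Turán densities for daisies and hypercubes, *Bull. London Math. Soc.* 56 (2024); arXiv:2401.16289.
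5. K. A. Johnson and R. Entringer, Largest induced subgraphs of the $n$-cube that contain no 4-cycles, *J. Combin. Theory Ser. B* 46 (1989), 346–355.
6. E. A. Kostochka, Piercing the edges of the $n$-dimensional unit cube, *Diskret. Analiz* 28 (1976), 55–64.
7. M. Pejić, A note on Turán densities of daisies and hypergraph products, arXiv:2611.25244 (2026). Our comparisons refer to the version with this title. We have not seen the full text of another version, titled *On Turán problems for hypercubes, daisies and hypergraph products*.
8. B. Patkós and C. Tompkins, Crown-free families and forbidden subposets with $e(P)\in\{1,2\}$, arXiv preprint, August 2026.
9. O. Pikhurko, J. Yang and X. Zhu, Turán densities of hypergraph augmentations, arXiv:2610.11757 (2026).
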